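\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\op}{\boldsymbol\rho}
\newcommand{\init}{\mathrm{in}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\sE}{\mathsf E}
\newcommand{\sw}{\mathsf w}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
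\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\title[Vlasov--Poisson in the thermodynamic limit]{On the Derivation of the Vlasov--Poisson Equation for Coulomb Matter in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{81V70, 35Q83, 81Q20, 82C10.}
\keywords{thermodynamic limit, electron gas, Coulomb potential, Vlasov equation, Pauli principle, modulated energy.}

\begin{document}

\begin{abstract}
We derive the Vlasov--Poisson equation from the Schr\"odinger dynamics of fermions at high density, with the exact Coulomb interaction and charges of either sign. The error per unit volume is bounded by a power of the initial error and of the inverse density. The constants do not depend on the volume, so the thermodynamic limit may be taken first. The quantum state need not be quasi-free, and the classical solution only has to be bounded, with bounded momenta and field. For the electron gas, the result holds on every finite time interval and applies to the exact ground state released from a periodic potential. The proof rests on a Vlasov equation for the occupation numbers of coherent states, which are bounded operators by the Pauli principle.
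\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main result}

The subject of this paper is the quantum dynamics of dense Coulomb matter in a box of arbitrary size, and its approximation by the Vlasov--Poisson equation. The box is the torus $\T=(\R/L\Z)^3$, $L\ge1$, and the interaction is the periodic Coulomb potential $K$, defined by
\begin{equation}\label{eq:K}
-\Delta K=\delta_0-L^{-3},\qquad \int_\T K=0 .
\end{equation}
Each particle has a label $\sigma\in\{1,\dots,q\}$, which encodes its species and spin and fixes its mass $m=m_\sigma>0$ and charge $e=e_\sigma\in\R$. Any net charge is compensated by the uniform background in~\eqref{eq:K}. The electron gas corresponds to $m_\sigma=e_\sigma=1$, and the hydrogen plasma to charges of both signs.

The state is a density operator $\op$ on $\cH_N=\bigwedge^NL^2(\T;\mathbb C^q)$, with trace one and finite kinetic energy. It solves
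\begin{equation}\label{eq:S}
i\hbar\,\partial_t\op=[H,\op],\quad \op(0)=\op^\init,\qquad
H=\sum_{i=1}^N\frac{|p_i|^2}{2m_i}+h^3\sum_{i<j}e_ie_jK(x_i-x_j),
\end{equation}
where $p=-i\hbar\nabla$ and $h=2\pi\hbar$. The corresponding kinetic equation, for $f=f(t,x,\xi,\sigma)$, is
\begin{equation}\label{eq:V}
\partial_tf+\frac\xi m\cdot\nabla_xf+eE_f\cdot\nabla_\xi f=0,\qquad E_f=-\nabla V_f,\quad V_f=K*\rho_f,
\end{equation}
with charge density $\rho_f=\sum_\sigma\int ef\dd\xi$ and current $j_f=\sum_\sigma\int e\frac\xi mf\dd\xi$.

The operator $H$ is a multiple of the usual Coulomb Hamiltonian, with lengths measured in units of $2\pi^2\hbar$ Bohr radii. If $h^3N/L^3$ is of order one, the physical density is of order $\hbar^{-6}$. The units of length and time are then the Thomas--Fermi screening length and the plasma period. Thus $\hbar\to0$ is the limit of high density, and the thermodynamic limit is $L\to\infty$ at fixed $\hbar$. The usual mean-field scaling $\hbar\sim N^{-1/3}$ is the case of bounded $L$, that is, of a sample a few screening lengths across.

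In the mean-field scaling, the Vlasov equation was derived for regular interactions by Narnhofer and Sewell~\cite{NS} and by Spohn~\cite{Sp}. Rates were later obtained by passing through the Hartree--Fock equation \cite{EESY,BPS,BJPSS,BPSS}. The second half of this route is well understood for the Coulomb potential~\cite{LP,LS,CLS2}. In particular, Chong, Lafleche and Saffirio~\cite{CLS2} reached the rate $\hbar$ in $L^2$ by a weak-strong estimate on square roots, and suggested that it could help with the many-body problem. In the first half, the singularity has been an obstacle. The result of~\cite{PRSS} is conditional on bounds for the Hartree--Fock evolution. Those of~\cite{CLS1} require a potential $|x|^{-a}$ with $a<1/2$, a cutoff, or a vanishing time interval, and~\cite{CLL} uses a cutoff. The exact potential has been treated for monokinetic data~\cite{GP2}, and a one-dimensional result is given in~\cite{CSZZ}.

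Less is known for extended systems. At equilibrium, the thermodynamic limit of Coulomb matter exists~\cite{LL}, and the energy of the dense electron gas is given to leading orders by Hartree--Fock theory~\cite{GS}. For the dynamics, Fresta, Porta and Schlein~\cite{FPS1,FPS2} derived the Hartree equation with errors independent of the volume. Their potentials are smooth, and in the non-relativistic case the time is short. The works \cite{LeSa,Sm,BGLN} on infinite gases start from the Hartree equation. We know of no earlier derivation of a kinetic equation from the many-body dynamics of an extended Coulomb system.

We give such a derivation here. It takes the form of a weak-strong stability estimate between~\eqref{eq:S} and~\eqref{eq:V}, uniform in $L$ and $N$, which does not use the Hartree equation.

\subsection{Notations}

\subsubsection{Functional spaces}
We write $z=(x,\xi,\sigma)$. Integrals in $z$ include the sum over $\sigma$, and $\fint=L^{-3}\int$ for integrals in $x$ or $z$. All $L^2$ and $H^s$ norms are taken with this normalized measure, so they measure quantities per unit volume. The $L^1$ and $L^\infty$ norms are the usual ones. For an operator $b$, $\|b\|_1$ is the trace norm and $\|b\|_\infty$ the operator norm. If $b$ acts on one particle, then $\dG(b)=\sum_ib_i$.

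Operators on $\cH_N$ are taken in the Heisenberg picture at time $t$, and $\av A=\Tr(\op^\init A)$. We set $\Psi=\sqrt{\op^\init}$, an element of the space $\fh$ of Hilbert--Schmidt operators on $\cH_N$. Then $\|A\Psi\|_\fh^2=\av{A^*A}$. For $\fh$-valued functions of $x$ or $z$ we write $(a,b)=\operatorname{Re}\fint\Tr(a^*b)$ and $\|a\|^2=(a,a)$.

\subsubsection{Coherent states and occupation numbers}
Fix a real radial function $\varphi\in C_c^\infty$, supported in the unit ball, with $\int\varphi^2=1$. Let $\varphi_\hbar=\hbar^{-3/4}\varphi(\cdot/\sqrt\hbar)$ and $g_\hbar=\varphi_\hbar^2$. Let $P_z$ be the projection on the state
\[
\psi_z(y)=\varphi_\hbar(y-x)\,\ee^{i\xi\cdot(y-x)/\hbar}\otimes|\sigma\rangle .
\]
We define
\[
F(z)=\dG(P_z),\qquad \tilde f(z)=\av{F(z)},\qquad T_a=h^{-3}\int a(z)P_z\dd z .
\]
The occupation number $F(z)$ is an orthogonal projection, by the Pauli principle. Its expectation $\tilde f$ is the Husimi function, and $\int aF\dd z=h^3\dG(T_a)$.

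On the component $\sigma$ one has $h^{-3}\int\xi^\alpha P_z\dd\xi=\varphi_\hbar(\cdot-x)\,p^\alpha\,\varphi_\hbar(\cdot-x)$. With the charge operator $\varrho=h^3\sum_ie_i\delta_{x_i}$ and the kinetic energy $\cT$ defined below, this gives
\begin{equation}\label{eq:husimi}
\sum_\sigma\int eF\dd\xi=g_\hbar*\varrho,\qquad
\partial_t\rho_{\tilde f}+\dv j_{\tilde f}=0,\qquad
\fint\frac{|\xi|^2}{2m}\tilde f\dd z=\cT+O(\hbar),
\end{equation}
where the term $O(\hbar)$ is constant in time.

\subsection{Main result}
The kinetic and potential energies per unit volume are
\[
\cT=\frac{h^3}{L^3}\Big\langle\sum_i\frac{|p_i|^2}{2m_i}\Big\rangle,\qquad
\cU=\frac{h^6}{L^3}\Big\langle\sum_{i<j}e_ie_jK(x_i-x_j)\Big\rangle .
\]
We compare $\op$ with $f$ through $\cD=D+|\cK|+|\cW|$, where
\begin{gather*}
D=\|(F-f)\Psi\|_{H^{-1}},\qquad \cK=\cT-\fint\frac{|\xi|^2}{2m}f\dd z,\\
\cW=\cU-\fint\av\varrho\,V_f+\frac12\fint|E_f|^2 .
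\end{gather*}
Here $H^{-1}$ is the Sobolev space of $\fh$-valued functions on the phase space. The term $\cW$ is the modulated potential energy, which controls the difference of the electric fields.

\begin{theorem}\label{thm:main}
Let $M\ge1$ and $T>0$. There exist $\hbar_0,C>0$, depending only on $M$, $T$, $\varphi$ and the masses and charges, with the following property. Let $\hbar\le\hbar_0$, $L\ge1$ and $h^3N\le ML^3$. Let $f$ be a weak solution of~\eqref{eq:V} on $[0,T]$ such that
\begin{equation}\label{eq:hyp}
0\le f\le M,\qquad |E_f|\le M,\qquad f=0\ \text{ for }|\xi|\ge M,
\end{equation}
and let $\op$ be a solution of~\eqref{eq:S} with $\cD(0)\le1$. Then
\begin{equation}\label{eq:main}
\sup_{0\le t\le T}\cD(t)\le C\big(\cD(0)^{1/3}+\hbar^{1/600}\big).
\end{equation}
\end{theorem}

The main examples are $\Z^3$-periodic solutions with $L\in\mathbb N$, for which $M$ does not depend on $L$. For bounded periodic data with bounded momenta, such solutions exist for a short time by the usual estimate on the momentum support. For the electron gas they exist for every $T$. Indeed, the bound of Batt and Rein~\cite{BR} on the support of periodic classical solutions depends on the data only through their supremum and support, so it passes to bounded data by approximation (see also~\cite{Pa}).

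Our second result provides initial states.

\begin{theorem}\label{thm:data}
Let $0\le f^\init\le1$ be $\Z^3$-periodic in $x$ and vanish for large $|\xi|$. Let $L\in\mathbb N$ and $N=\sum_\sigma\lfloor h^{-3}\iint f^\init(x,\xi,\sigma)\dd x\dd\xi\rfloor$. The following holds for small $\hbar$, with constants independent of $L$ and $\hbar$.
\begin{enumerate}
\item[(i)] There is a state $\op^\init$ such that $\cD(0)\le C\hbar^{1/4}$.
\item[(ii)] Consider the electron gas, and let $f^\init=\mathbf 1_{\{|\xi|^2/2+\Phi(x)<0\}}$ with $\Phi$ Lipschitz and $\Z^3$-periodic. Put $U=\Phi-V_{f^\init}$. If $\op^\init$ is any ground state of $H+\sum_iU(x_i)$ on $\cH_N$, then $\cD(0)\le C\hbar^{1/16}$. Consequently, for every $T>0$,
\[
\sup_{L\in\mathbb N}\ \sup_{0\le t\le T}\cD(t)\le C_T\,\hbar^{1/600}.
\]
\end{enumerate}
\end{theorem}

The relation $\Phi=U+V_{f^\init}$ is the Thomas--Fermi equation in the external potential $U$. Part (ii) therefore describes the exact, correlated ground state after this potential is switched off.

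\begin{remark}
Since $D^2=\|\tilde f-f\|_{H^{-1}}^2+\|(F-\tilde f)\Psi\|_{H^{-1}}^2$, the theorem controls fluctuations as well as expectations. For $a\in C^1_c$, duality gives
\[
\fint_\T\Big\langle\Big|\int a(x-y,\xi,\sigma)\,(F-f)(z)\dd z\Big|^2\Big\rangle\dd y\le C_aD^2 .
\]
If $\op^\init$ and $f$ are invariant under $\Z^3$, the average over $y$ reduces to an average over any unit cell, and the estimate is local.
\end{remark}

\begin{remark}
The exponents in~\eqref{eq:main} are not optimized. Condition~\eqref{eq:hyp} allows sharp Fermi surfaces but excludes thermal tails. Some restriction on $f$ is needed, since uniqueness for~\eqref{eq:V} fails in larger classes~\cite{NU}. The Pauli principle is essential to the proof. We obtain nothing for classical Coulomb particles in three dimensions, for which the mean-field limit remains open~\cite{DJ,NN}.
\end{remark}

\subsubsection{Strategy}
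As in~\cite{CLS2}, we work in an $L^2$ space, with the square root of the density operator, and we use that both solutions are bounded in phase space. In Section~\ref{sec:eq} we show that $F\Psi$ solves the Vlasov equation up to an error $\hbar^{1/10}$, with a force $\sE$ that is itself an operator. This is close in spirit to the quantum empirical measures of Golse and Paul~\cite{GP1}. The Pauli bound, used for Husimi functions in~\cite{FLS}, holds here in operator norm. Hence $\|F\sE\Psi\|_\fh\le\|\sE\Psi\|_\fh$, and the nonlinear term can be estimated as if $F$ were a bounded function.

In Section~\ref{sec:stab} we adapt the $H^{-1}$ uniqueness arguments of Robert~\cite{Ro} and Loeper~\cite{Lo}, with the kinetic gain on the logarithm exploited by Iacobelli~\cite{Ia}. This only controls bounded momenta. Two difficulties remain in a large volume. The Coulomb force is not integrable at infinity. Also, the error may concentrate in a few cells, so local bounds that are superlinear in the error cannot be averaged. We deal with both through a modulated energy, in the tradition of~\cite{Br,Se}, which contains the field and the kinetic energy of the fast particles. Its derivative is controlled by $H^{-1}$ norms once a total time derivative has been extracted. Theorem~\ref{thm:data} is proved in Section~\ref{sec:data}.

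\section{An operator-valued Vlasov equation}\label{sec:eq}

In this section and the next, $\hbar$ is small, $h^3N\le ML^3$ and $f$ satisfies~\eqref{eq:hyp}. The constants, including those implicit in $\lesssim$ and $O(\cdot)$, depend only on $M$, $T$, $\varphi$ and the masses and charges.

Fix a radial probability density $\theta\in C_c^\infty$, supported in the unit ball, and let $\theta_s=s^{-3}\theta(\cdot/s)$. We set
\[
r=\hbar^{1/4},\qquad \vartheta=\theta_r*g_\hbar,\qquad \sE=-\nabla K*\vartheta*\varrho .
\]
Let $Y$ be the kernel of $(1-\Delta)^{-1}$ on $\T$, so that
\begin{equation}\label{eq:split}
\nabla K=\nabla Y+Y*\nabla K .
\end{equation}
In particular $E_f=-\nabla Y*\rho_f+Y*E_f$. By~\eqref{eq:hyp}, it follows that uniformly in $L$,
\begin{equation}\label{eq:loglip}
|E_f(x)-E_f(x')|\lesssim|x-x'|\log\frac1{|x-x'|}\qquad\text{for }|x-x'|\le\tfrac12 .
\end{equation}
Thus, if $\nu$ is a probability density supported in $\{|x|\le s\}$ with $s\le1/2$, then
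\begin{equation}\label{eq:moll}
\|\nu*E_f-E_f\|_{L^\infty}+\|\nu*\nabla Y-\nabla Y\|_{L^1}\lesssim\sqrt s .
\end{equation}

\subsection{Consequences of the exclusion principle}
Let $\cA$ be the space of operators $B=c+h^3\dG(b)$, with $c\in\mathbb C$ and $b$ of trace class. We identify $B$ with the pair $(c,b)$ and set $\tn B=|c|+h^3\|b\|_1$. Let $\cH^{(j)}$ be the space of $N$-particle functions that are antisymmetric in the variables other than the $j$-th.

\begin{lem}\label{lem:pauli}
Let $B\in\cA$.
\begin{enumerate}
\item[(i)] One has $\|B\|_\infty\le\tn B$. Moreover, $\tn{\int aF\dd z}\le\|a\|_{L^1}$ for $a\in L^1$.
\item[(ii)] Let $Q\ge0$ be a bounded one-particle operator, and let $O_j$ be a contraction of $\cH^{(j)}$ for each $j$. Then
\[
\Big|\Big\langle B^*\,h^3\sum_jQ_j^{1/2}O_jQ_j^{1/2}\Big\rangle\Big|\le\tn B\big(2h^3\av{\dG(Q)}+h^3\|Q\|_\infty\big).
\]
\end{enumerate}
\end{lem}

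\begin{proof}
For unit vectors $g,g'$, the operator $\dG(|g\rangle\langle g'|)=a^*(g)a(g')$ has norm at most one on antisymmetric functions. The singular value decomposition then gives $\|\dG(b)\|_\infty\le\|b\|_1$, and (i) follows.

For (ii), it suffices to consider a unit vector $\phi\in\cH_N$. Write $B=B^{(j)}+h^3b_j$. The operator $B^{(j)}$ commutes with $Q_j$ and has norm at most $\tn B$ on $\cH^{(j)}$. Therefore
\[
|\langle B\phi,Q_j^{1/2}O_jQ_j^{1/2}\phi\rangle|\le\tn B\,\|Q_j^{1/2}\phi\|^2+h^3\|b_j\phi\|\,\|Q\|_\infty^{1/2}\|Q_j^{1/2}\phi\| .
\]
We sum over $j$ by the Cauchy--Schwarz inequality, using $\sum_j\|b_j\phi\|^2\le\|b^*b\|_1\le\|b\|_1^2$.
\end{proof}

\subsection{A lower bound on the energy}
The next lemma is a form of the stability of matter. Its proof follows Onsager's smearing argument~\cite{On}.

\begin{lem}\label{lem:energy}
For every state, $\ \cU\ge\frac12\|\sE\Psi\|^2-C\hbar^2(1+\cT)$.
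\end{lem}

\begin{proof}
Let $Y_\hbar$ be the kernel of $(\hbar^{-2}-\Delta)^{-1}$ on $\T$, and write $K=K_\hbar+Y_\hbar-\hbar^2L^{-3}$. The constant contributes $O(\hbar^2)$ to $\cU$. For $k\ne0$, the Fourier multiplier of $K_\hbar$ is $|k|^{-2}(1+\hbar^2|k|^2)^{-1}$. It dominates $|k|^{-2}|\widehat\vartheta(k)|^2$, because $|\widehat\vartheta(k)|^2\le(1+cr^2|k|^2)^{-1}$. Since $K_\hbar(0)\lesssim1/\hbar$, the contribution of $K_\hbar$ is at least $\frac12\|\sE\Psi\|^2-C\hbar^2$.

Let $d_i$ be the distance from $x_i$ to the nearest other particle, and $r_i=\min(d_i/2,\hbar)$. Let $\nu_i$ be the uniform measure of mass $(r_i/\hbar)/\sinh(r_i/\hbar)$ on the sphere of radius $r_i$ about $x_i$. By the mean value property, $\iint Y_\hbar(x-y)\dd\nu_i(x)\dd\nu_j(y)=Y_\hbar(x_i-x_j)$ for $i\ne j$. As $Y_\hbar$ is positive definite,
\[
\sum_{i<j}e_ie_jY_\hbar(x_i-x_j)\ge-C\sum_i\frac1{r_i}\ge-C\sum_i\Big(\frac1\hbar+\hbar\,d_i^{-2}\,\mathbf 1_{d_i\le2\hbar}\Big).
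\]
It remains to show that
\begin{equation}\label{eq:nn}
\sum_i\av{d_i^{-2}\,\mathbf 1_{d_i\le2\hbar}}\lesssim\sum_i\av{-\Delta_i}+N .
\end{equation}
For antisymmetric functions on $\R^3$ with $q$ internal states, Lieb and Yau \cite[Theorem~5]{LY} proved that $\sum_i\av{d_i^{-2}}\le Cq^{2/3}\sum_i\av{-\Delta_i}$. To pass to the torus, take a partition $\sum_\alpha\zeta_\alpha^2=1$, with supports in balls of radius $1/4$, bounded overlap and bounded gradients. For each $(\alpha_1,\dots,\alpha_N)$, multiply the wave function by $\prod_i\zeta_{\alpha_i}(x_i)$, and apply the Euclidean inequality to each group of particles sharing the same index. Then sum over all $(\alpha_1,\dots,\alpha_N)$. The localization costs $CN$ in kinetic energy. A particle with $d_i\le2\hbar$ is in the same group as its nearest neighbor with total weight bounded below, because $\sum_\alpha\zeta_\alpha(x)^2\zeta_\alpha(y)^2\ge c$ for $|x-y|\le2\hbar$. This proves~\eqref{eq:nn}.
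\end{proof}

We will use the following smeared version of $\cW$:
\[
\cW_r=\cU-(\sE\Psi,(\vartheta*E_f)\Psi)+\tfrac12\|\vartheta*E_f\|^2 .
\]
The middle term is $-\fint\av\varrho\,\vartheta*\vartheta*V_f$, and $|V_f-\vartheta*\vartheta*V_f|\le4rM$. Hence
\begin{equation}\label{eq:Wr}
|\cW_r-\cW|\lesssim r,\qquad \cW_r\ge\tfrac12\|(\sE-\vartheta*E_f)\Psi\|^2-C\hbar^2(1+\cT).
\end{equation}
Assume now that $\cD(0)\le1$. Then $\cT$, $\|\sE\Psi\|$ and $\cU$ are bounded at $t=0$, by~\eqref{eq:Wr}. We also have $D\le\|(F-f)\Psi\|\lesssim1$ at all times, since $F^2=F$. The conservation of $\cT+\cU$ and Lemma~\ref{lem:energy} then give
\begin{equation}\label{eq:apriori}
\cT+\|\sE\Psi\|+\cD\lesssim1\qquad\text{on }[0,T].
\end{equation}

\subsection{Trace norm bounds for commutators}
For a function $w$ on $\T$, let $P_z[w]$ be the operator with kernel
\[
P_z(y,y')\int_0^1w\big(y'+\tau(y-y')\big)\dd\tau ,
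\]
the integral being taken along the short segment from $y'$ to $y$. Since $\nabla_\xi P_z$ has kernel $\frac i\hbar(y-y')P_z(y,y')$, an integration by parts gives, for smooth $V$,
\begin{equation}\label{eq:comm}
\frac i\hbar[V,T_a]=-h^{-3}\int\nabla_\xi a(z)\cdot P_z[\nabla V]\dd z .
\end{equation}
Suppose that $w$ is supported in a ball of radius $s\le1/4$ and that $|\partial^\alpha w|\le As^{-|\alpha|}$ for $|\alpha|\le5$. Then
\begin{equation}\label{eq:Pw}
\|P_z[w]\|_1\lesssim A,\qquad \|P_z[w]-w(x)P_z\|_1\lesssim A\sqrt\hbar/s ,
\end{equation}
and both operators vanish unless $x$ is within $\sqrt\hbar$ of the support of $w$. Indeed, for $w(y)=\ee^{ik\cdot y}$, the operator $P_z[w]$ is an average of rank-one operators of norm one, each within $|k|\sqrt\hbar$ of $w(x)P_z$ in trace norm. In general, the Fourier coefficients of $w$ satisfy $\sum_k|w_k|(1+s|k|)\lesssim A$.

By Newton's theorem,
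\begin{equation}\label{eq:W}
K=K*\vartheta*\vartheta+W+\text{const},\qquad W=\frac1{4\pi|\cdot|}-\frac1{4\pi|\cdot|}*\vartheta*\vartheta ,
\end{equation}
where $W$ is supported in $\{|x|\le4r\}$ and $|\partial^\alpha W(x)|\le C_\alpha|x|^{-1-|\alpha|}$. The following estimate is a variant of the commutator bound of Lafleche and Saffirio~\cite{LS}.

\begin{lem}\label{lem:short}
If $a$ is Lipschitz and vanishes for $|\xi|\ge R$, then for every $y\in\T$,
\[
h^3\Big\|\frac i\hbar[W(\cdot-y),T_a]\Big\|_1\le C_R\,\hbar^{1/10}\|a\|_{W^{1,\infty}} .
\]
\end{lem}

\begin{proof}
Let $s_0=\hbar^{7/10}$. With a dyadic partition, write $W=W_0+\sum_sW_s$. Here $W_0$ is supported in $\{|x|\le2s_0\}$, and $W_s$ is supported where $|x|\sim s$, with $s_0\lesssim s\lesssim r$.

By~\eqref{eq:comm} and~\eqref{eq:Pw}, $W_s$ contributes at most $C_Rs^{-2}(s+\sqrt\hbar)^3\|a\|_{W^{1,\infty}}$. The sum over $s$ of $s^{-2}(s+\sqrt\hbar)^3$ is bounded by $C(r+\hbar^{3/2}s_0^{-2})\lesssim\hbar^{1/10}$.

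For $W_0$ we use no cancellation. We have $\|W_0(\cdot-y)P_z\|_1\lesssim s_0^{1/2}\hbar^{-3/4}$, and this operator vanishes unless $|x-y|\lesssim\sqrt\hbar$. The contribution of $W_0$ is thus at most $C_R\|a\|_{L^\infty}$ times $\hbar^{-1}\hbar^{3/2}\hbar^{-3/4}s_0^{1/2}=\hbar^{1/10}$.
\end{proof}

\subsection{The equation for the occupation numbers}
We shall test the equation against functions built from $F$ itself. For this reason we allow test functions with values in $\cA$.

\begin{prop}\label{prop:eq}
Assume that $\cD(0)\le1$. Let $z\mapsto B(z)\in\cA$ vanish for $|\xi|\ge R$ and satisfy $\tn{\partial_z^\alpha B(z)}\le A$ for $|\alpha|\le8$. Then, with all operators taken at the same time,
\begin{equation}\label{eq:opV}
\Big|(B\Psi,\partial_tF\,\Psi)-\Big(\frac\xi m\cdot\nabla_xB\,\Psi,F\Psi\Big)-\big(e\nabla_\xi B\,\Psi,F\,(\vartheta*\sE)\Psi\big)\Big|\le C_RA\,\hbar^{1/10}.
\end{equation}
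\end{prop}

\begin{proof}
Let $a$ be a smooth scalar function with $\|a\|_{W^{1,\infty}}\le1$, supported where $|x-x_0|\le1/4$ and $|\xi|\le R+1$. Let $O$ be the ball of radius $1/3$ about $x_0$, and set
\[
\operatorname{Rem}(a)=\int\Big(a\,\partial_tF-\frac\xi m\cdot\nabla_xa\,F-e\nabla_\xi a\cdot F\,(\vartheta*\sE)(x)\Big)\dd z .
\]
We claim that for every $B_0\in\cA$ with $\tn{B_0}\le1$,
\begin{equation}\label{eq:rem}
|\av{B_0^*\operatorname{Rem}(a)}|\le C_R\,\hbar^{1/10}\Big(1+h^3\av{\dG(\mathbf 1_O)}+\int_O\|\sE(y)\Psi\|_\fh\dd y\Big).
\end{equation}
This implies~\eqref{eq:opV}. Indeed, split $B$ by a partition of unity in $x$ into $O(L^3)$ pieces, supported in balls of radius $1/8$. Expand each piece as $\sum_kB_k\,\zeta(z)\ee^{ik\cdot z}$, where $\zeta$ is a cutoff and $k$ runs over a fixed lattice of $\R^6$. Since $\tn{B_k}\le C_RA(1+|k|)^{-8}$, the bounds~\eqref{eq:rem} can be summed over $k$. We then sum over the pieces, divide by $L^3$ and use~\eqref{eq:apriori}.

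To prove~\eqref{eq:rem}, we start from
\[
\int a\,\partial_tF\dd z=h^3\dG\Big(\frac i\hbar\Big[\frac{|p|^2}{2m},T_a\Big]\Big)+h^6\sum_{i\ne j}\frac i\hbar\big[e_ie_jK(x_i-x_j),(T_a)_i\big].
\]
For fixed $N$ the right-hand side is a bounded operator, which justifies the differentiation. We split $K$ as in~\eqref{eq:W}.

\smallskip\noindent\emph{Kinetic term.} Since $[\nabla,T_a]=T_{\nabla_xa}$, we have $\frac i\hbar[|p|^2,T_a]=p\cdot T_{\nabla_xa}+T_{\nabla_xa}\cdot p$. Moreover $\|(p-\xi)P_z\|_1\lesssim\sqrt\hbar$. By Lemma~\ref{lem:pauli}(i), this term equals $\int\frac\xi m\cdot\nabla_xa\,F\dd z$ up to an operator of norm $C_R\sqrt\hbar$.

\smallskip\noindent\emph{Short-range term.} The contribution of $W$ is $h^3\sum_jS_j$, where
\[
S_j=h^3e_j\sum_{i\ne j}\frac i\hbar\big[eW(\cdot-x_j),T_a\big]_i .
\]
The operator $S_j$ acts at fixed $(x_j,\sigma_j)$ and vanishes unless $x_j\in O$. By Lemma~\ref{lem:short}, and Lemma~\ref{lem:pauli}(i) applied to the other $N-1$ particles, its norm on $\cH^{(j)}$ is at most $C_R\hbar^{1/10}$. Lemma~\ref{lem:pauli}(ii) with $Q=\mathbf 1_O$ bounds this contribution by the right-hand side of~\eqref{eq:rem}.

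\smallskip\noindent\emph{Long-range term.} The field created on particle $i$ by the others through $K*\vartheta*\vartheta$ is $\vartheta*\sE^i$, where
\[
\sE^i(y)=\sE(y)+h^3e_i(\nabla K*\vartheta)(y-x_i)
\]
does not depend on particle $i$. By~\eqref{eq:comm}, the long-range term is
\[
h^3\sum_i\int_O(G_y)_i\cdot\sE^i(y)\dd y,\qquad G_y=h^{-3}\int e\nabla_\xi a(z)\,P_z[\vartheta(\cdot-y)]\dd z .
\]
Applying~\eqref{eq:Pw} with $s=2r$ and $A\sim r^{-3}$, we find
\[
h^3\|G_y\|_1\le C_R,\qquad h^3\big\|G_y-T_{e\vartheta(\cdot-y)\nabla_\xi a}\big\|_1\le C_R\sqrt\hbar/r=C_R\hbar^{1/4}.
\]
Since $|\nabla K*\vartheta|\lesssim r^{-2}$, replacing $\sE^i$ by $\sE$ costs $C_Rh^3r^{-2}$ in operator norm. Replacing next $G_y$ by $T_{e\vartheta(\cdot-y)\nabla_\xi a}$ costs $C_R\hbar^{1/4}\int_O\|\sE(y)\Psi\|_\fh\dd y$, because $\sE(y)$ stands on the right and acts first. What remains is $\int e\nabla_\xi a\cdot F\,(\vartheta*\sE)(x)\dd z$. This proves~\eqref{eq:rem}.
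\end{proof}

\section{Stability estimates uniform in the volume}\label{sec:stab}

We assume that $\cD(0)\le1$ and introduce
\[
u=(F-f)\Psi,\qquad \bar E=\vartheta*\vartheta*E_f,\qquad \sw=(\vartheta*\sE-\bar E)\Psi .
\]
Let $\Theta$ be smooth and nondecreasing, with $\Theta=0$ on $(-\infty,0]$ and $\Theta=1$ on $[1,\infty)$. We split the kinetic energy as $|\xi|^2/2m=\kappa+\omega$, where
\[
\omega(t,\xi,\sigma)=\frac{|\xi|^2}{2m}\,\Theta\big(|\xi|-M-|e|Mt\big)^2 .
\]
Then $\omega$ vanishes on the support of $f$, and $\kappa$ vanishes for $|\xi|\ge R_1=M+MT\max|e_\sigma|+1$. On bounded sets, $|\nabla_\xi\omega|^2\lesssim\omega$. Since the cutoff moves outward and $|\bar E|\le M$, we also have
\begin{equation}\label{eq:super}
\partial_t\omega+e\bar E\cdot\nabla_\xi\omega\lesssim\omega .
\end{equation}
Let $\chi(\xi)\in[0,1]$ be smooth, equal to $1$ for $|\xi|\le R_1$ and to $0$ for $|\xi|\ge R_1+1$. Let $\tilde\chi=\chi(\cdot/2)$, which equals $1$ on the support of $\chi$. We will estimate the two quantities
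\[
D_0=\|\tilde\chi u\|_{H^{-1}},\qquad \cR=\cW_r+\Omega+C_0r,\qquad\text{where }\ \Omega=\fint\omega\tilde f\dd z .
\]
By~\eqref{eq:Wr} and~\eqref{eq:apriori}, the constant $C_0$ can be chosen so that
\begin{equation}\label{eq:coercive}
\cR\ge\tfrac12\|\sw\|^2+\Omega .
\end{equation}
Finally, $\eps\in[r,1/8]$ is a parameter, and $\Lambda=C_1\sqrt{\log(1/\eps)}$ for a large constant $C_1$.

\subsection{Bound on the low momenta}

\begin{prop}\label{prop:low}
For $t\in[0,T]$,
\[
D_0(t)^2\lesssim\ee^{2\Lambda t}\big(\Lambda^2D(0)^2+\eps+\hbar^{1/10}\eps^{-9}\big)+\int_0^t\ee^{2\Lambda(t-s)}\cR(s)\dd s .
\]
\end{prop}

\begin{proof}
Let $E_\eps=\theta_\eps*E_f$, and let $Z_{t,s}$ be the flow of $(\xi/m,eE_\eps)$ from time $s$ to time $t$. It preserves the measure and changes momenta by $O(1)$. By~\eqref{eq:loglip}, $|\partial^\alpha E_\eps|\lesssim\eps^{1-|\alpha|}\log(1/\eps)$ for $1\le|\alpha|\le8$. The linearized flow is of second order, with $|\delta\ddot x|\le\Lambda^2|\delta x|$. Hence, for $s\le t$ and $1\le|\alpha|\le8$,
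\begin{equation}\label{eq:flow}
|\nabla_\xi Z_{t,s}|\lesssim\ee^{\Lambda(t-s)},\qquad |\nabla_xZ_{t,s}|\lesssim\Lambda\ee^{\Lambda(t-s)},\qquad |\partial^\alpha Z_{t,s}|\lesssim\eps^{1-|\alpha|}\ee^{C\Lambda}.
\end{equation}

Let $J_\eps$ be an even mollifier at scale $\eps$ in $(x,\xi)$. For fixed $t$, define
\[
U(s)=\tilde\chi\,J_\eps\big(u(s)\circ Z_{s,t}\big),\qquad 0\le s\le t .
\]
Since $\|u\|\lesssim1$, we have $\|U(t)-\tilde\chi u(t)\|_{H^{-1}}\lesssim\eps$. For any $a_0\in H^1$,
\[
(a_0,U(s))=(a(s),u(s)),\qquad\text{where } a(s)=J_\eps(\tilde\chi a_0)\circ Z_{t,s}.
\]
The function $a$ has bounded momentum support and solves $\partial_sa+\frac\xi m\cdot\nabla_xa+eE_\eps\cdot\nabla_\xi a=0$. By~\eqref{eq:flow},
\[
\|\nabla_\xi a(s)\|\lesssim\ee^{\Lambda(t-s)}\|a_0\|_{H^1},\qquad \|a(0)\|_{H^1}\lesssim\Lambda\ee^{\Lambda t}\|a_0\|_{H^1}.
\]
In particular, $\|U(0)\|_{H^{-1}}\lesssim\Lambda\ee^{\Lambda t}D(0)$.

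To differentiate $\|U(s)\|^2_{H^{-1}}$ at a given time $s$, we take $a_0=(1-\Delta_{x,\xi})^{-1}U(s)$, so that $\|a_0\|_{H^1}=\|U(s)\|_{H^{-1}}$. At that time $a(s,z)=B(z)\Psi$, with
\[
B(z)=\int k(z,z')\,(F-f)(s,z')\dd z'
\]
for a scalar kernel $k$. The operators $J_\eps$ and $(1-\Delta_{x,\xi})^{-1}$ are convolutions with probability densities, and the flow preserves the measure. Together with~\eqref{eq:flow}, this gives $\int|\partial_z^\alpha k(z,z')|\dd z'\lesssim\eps^{-8}\ee^{C\Lambda}\lesssim\eps^{-9}$ for $|\alpha|\le8$. By Lemma~\ref{lem:pauli}(i), Proposition~\ref{prop:eq} applies with $A\lesssim\eps^{-9}$. Combining it with the equations for $f$ and $a$, we obtain
\[
\frac12\frac{\mathrm d}{\mathrm ds}\|U\|_{H^{-1}}^2=\Big(e\nabla_\xi a,\ F\sw+(\bar E-E_\eps)F\Psi-(E_f-E_\eps)f\Psi\Big)+O(\hbar^{1/10}\eps^{-9}).
\]
Now $\|F(z)\sw(x)\|_\fh\le\|\sw(x)\|_\fh$, and $|\bar E-E_\eps|+|E_f-E_\eps|\lesssim\sqrt\eps$ by~\eqref{eq:moll}. As the momenta are bounded on the support of $a$, it follows from~\eqref{eq:coercive} that
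\[
\frac{\mathrm d}{\mathrm ds}\|U\|_{H^{-1}}^2\lesssim\|U\|_{H^{-1}}\,\ee^{\Lambda(t-s)}\big(\sqrt{\cR(s)}+\sqrt\eps\big)+\hbar^{1/10}\eps^{-9}.
\]
We integrate in $s$ and absorb $\sup_s\|U(s)\|_{H^{-1}}$ in the left-hand side. The Cauchy--Schwarz inequality in time concludes the proof.
\end{proof}

\subsection{Bound on the modulated energy}

\begin{prop}\label{prop:mod}
For $t\in[0,T]$,
\[
\cR(t)\lesssim\cR(0)+D(0)^2+D_0(t)^2+\int_0^t(\cR+D_0^2)\dd s+\sqrt\eps+\hbar^{1/10}\eps^{-9}.
\]
\end{prop}

\begin{proof}
For a compactly supported weight $b(\xi,\sigma)$, write $u_b(x)=\sum_\sigma\int b\,u\dd\xi$. We set $u_0=u_{e\chi}$ and $u_1=u_{e\chi\xi/m}$. These functions are bounded in $L^\infty(\T;\fh)$, and by duality
\begin{equation}\label{eq:mom}
\|u_0\|_{H^{-1}}+\|u_1\|_{H^{-1}}\lesssim D_0 .
\end{equation}
If $b$ has bounded support and $|b|^2\lesssim\omega$, then $bf=0$, and the identity $F^2=F$ gives
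\begin{equation}\label{eq:tail}
\|u_b\|^2\lesssim\Omega .
\end{equation}

\smallskip\noindent\emph{Step 1: the derivative of $\cR$.} By the conservation of $\cT+\cU$ and~\eqref{eq:husimi},
\[
\cR=\text{const}-\fint\kappa\tilde f-\fint\av\varrho\,\vartheta*\vartheta*V_f+\tfrac12\|\vartheta*E_f\|^2 .
\]
Proposition~\ref{prop:eq} with the scalar test function $\kappa$ gives
\[
\frac{\mathrm d}{\mathrm dt}\fint\kappa\tilde f=\fint(-\partial_t\omega+e\bar E\cdot\nabla_\xi\kappa)\tilde f+\Big(\sum_\sigma\int e\nabla_\xi\kappa\,F\Psi\dd\xi,\ \sw\Big)+O(\hbar^{1/10}).
\]
The continuity equations for $\tilde f$ and $f$ give
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\Big(-\fint\av\varrho\,\vartheta*\vartheta*V_f+\tfrac12\|\vartheta*E_f\|^2\Big)
&=\fint j_{\tilde f}\cdot(\theta_r*\vartheta*E_f)+(j_f\Psi,\sw)\\
&=\fint j_{\tilde f}\cdot\bar E+(j_f\Psi,\sw)+O(\hbar^{1/4}),
\end{align*}
where we used~\eqref{eq:moll} with $\nu=g_\hbar$, and $\fint|j_{\tilde f}|\lesssim1$. Since $\xi/m=\nabla_\xi\kappa+\nabla_\xi\omega$ and $j_f=\sum_\sigma\int e\nabla_\xi\kappa\,f\dd\xi$, we find
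\[
\cR'=\fint(\partial_t\omega+e\bar E\cdot\nabla_\xi\omega)\tilde f-(u_{e\nabla_\xi\kappa},\sw)+O(\hbar^{1/10}).
\]
The weight $\nabla_\xi\kappa-\chi\xi/m=(1-\chi)\xi/m-\nabla_\xi\omega$ satisfies the assumptions of~\eqref{eq:tail}. By~\eqref{eq:super} and~\eqref{eq:coercive}, it follows that
\begin{equation}\label{eq:Rprime}
\cR'\le-(u_1,\sw)+C\cR+C\hbar^{1/10}.
\end{equation}

\smallskip\noindent\emph{Step 2: splitting the field.} We only control $u_1$ in $H^{-1}$, so the term $(u_1,\sw)$ cannot be estimated directly. Let $\tilde\vartheta=\vartheta*\theta_r$ and $\varrho_\sigma(x)=\int(1-\chi)F(x,\xi,\sigma)\dd\xi$. By~\eqref{eq:husimi} and~\eqref{eq:moll}, $\sw$ differs by $O(\hbar^{1/4})$ in $L^\infty(\T;\fh)$ from
\[
\sw_1=-\nabla K*\tilde\vartheta*\Big(u_0+\sum_\sigma e_\sigma\varrho_\sigma\Psi\Big).
\]
Using~\eqref{eq:split}, we write $-(u_1,\sw_1)=I_1+I_2+I_3$, with
\[
I_1=-(u_1,Y*\sw_1),\qquad I_2=\sum_\sigma e_\sigma(u_1,\nabla Y*\tilde\vartheta*\varrho_\sigma\Psi),\qquad I_3=(u_1,\nabla Y*\tilde\vartheta*u_0).
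\]
For the long waves, \eqref{eq:mom} gives $|I_1|\le\|u_1\|_{H^{-1}}\|\sw_1\|\lesssim D_0^2+\cR+\hbar^{1/2}$.

In $I_2$ we move the convolution onto $u_1$. Since $\|\nabla Y*\tilde\vartheta\|_{L^1}\lesssim1$, we have $(\nabla Y*\tilde\vartheta*u_1)(y)=B_y\Psi$, where the scalar product of the two vectors is understood, $B_y\in\cA$ and $\tn{B_y}\lesssim1$. Moreover $\varrho_\sigma(y)=h^3\dG(Q)$, with $0\le Q\le g_\hbar(\cdot-y)\lesssim\hbar^{-3/2}$. Lemma~\ref{lem:pauli}(ii) with $O_j=1$ then gives the linear bound
\[
|I_2|\lesssim\fint(1-\chi)\tilde f+\hbar^{3/2}\lesssim\Omega+\hbar^{3/2}.
\]

\smallskip\noindent\emph{Step 3: the term $I_3$ is a time derivative.} Let $\phi=Y*\theta_\eps*u_0$. Since $u_0$ and $u_1$ are bounded, \eqref{eq:moll} gives $I_3=(u_1,\nabla\phi)+O(\sqrt\eps)$. The function $e\chi(\xi)\phi(x)$ has the form $B(z)\Psi$ required in Proposition~\ref{prop:eq}, with $A\lesssim\eps^{-8}$. As $\nabla\chi$ vanishes on the support of $f$, we get
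\[
\frac12\frac{\mathrm d}{\mathrm dt}(\phi,u_0)=(\phi,\partial_tu_0)=(\nabla\phi,u_1)+\big(e^2\phi\,\nabla\chi,\ F\sw+\bar E\,F\Psi\big)+O(\hbar^{1/10}\eps^{-8}).
\]
We have $\|\phi\|\le\|u_0\|_{H^{-1}}\lesssim D_0$. By~\eqref{eq:tail}, the second term on the right is therefore bounded by $CD_0(\|\sw\|+\sqrt\Omega)\lesssim D_0^2+\cR$.

Inserting these bounds in~\eqref{eq:Rprime}, we arrive at
\[
\cR'\le\frac12\frac{\mathrm d}{\mathrm dt}(\phi,u_0)+C\big(\cR+D_0^2+\sqrt\eps+\hbar^{1/10}\eps^{-8}\big).
\]
We integrate in time, using $|(\phi,u_0)|\le\|u_0\|_{H^{-1}}^2\lesssim D_0^2$ and $D_0\lesssim D$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eta=\cD(0)+\hbar^{1/190}$. If $\eta\ge1/4$, the result follows from~\eqref{eq:apriori}. Otherwise we take $\eps=\eta^2\in[r,1/8]$, so that
\[
\sqrt\eps+\hbar^{1/10}\eps^{-9}\le2\eta .
\]
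By~\eqref{eq:husimi}, at any time,
\begin{equation}\label{eq:KOmega}
\cK=\Omega+(\kappa\Psi,u)+O(\hbar)=\Omega+O(D+\hbar).
\end{equation}
Together with~\eqref{eq:Wr}, this gives $\cR(0)\lesssim\eta$.

Let $y(t)=\ee^{-2\Lambda t}(\cR+D_0^2)$. In Proposition~\ref{prop:mod}, we bound $D_0(t)^2$ by Proposition~\ref{prop:low}, and we add the two estimates. The result is
\[
y(t)\lesssim\Lambda^2\eta+\int_0^ty(s)\dd s ,
\]
with a constant independent of $\Lambda$. By Gr\"onwall's lemma,
\[
\cR+D_0^2\lesssim\Lambda^2\ee^{2\Lambda T}\eta\lesssim\eta^{2/3},
\]
because $\Lambda=C_1\sqrt{2\log(1/\eta)}$.

Finally, $D\le D_0+\|(1-\tilde\chi)F\Psi\|\lesssim D_0+\sqrt\Omega\lesssim\eta^{1/3}$. Then $|\cK|\lesssim\eta^{1/3}$ by~\eqref{eq:KOmega}, and $|\cW|\lesssim\cR+\Omega+r\lesssim\eta^{2/3}$. Since $\eta^{1/3}\le\cD(0)^{1/3}+\hbar^{1/570}$, this proves~\eqref{eq:main}.
\end{proof}

\section{Admissible initial data}\label{sec:data}

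In this section we write $f=f^\init$, and constants may depend on $f$. We use Lieb's variational principle~\cite{Li} in the following form. If $0\le\gamma\le1$ and $\Tr\gamma=n\in\mathbb N$, there is a state of $n$ fermions with one-particle density matrix $\gamma$, whose two-particle density matrix is at most $(1-X)\,\gamma\otimes\gamma$. Here $X$ is the exchange operator. In this state, for $A\ge0$ and for an even function $w\ge0$, the exchange terms are nonnegative, so that
\begin{equation}\label{eq:lieb}
\operatorname{Var}\dG(A)\le\Tr(\gamma A^2),\qquad
\Big\langle\sum_{i\ne j}w(x_i-x_j)\Big\rangle\le\iint w(x-y)\,\gamma(x,x)\,\gamma(y,y)\dd x\dd y .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:data}]
(i) For each $\sigma$, let $\gamma_\sigma$ be the component $\sigma$ of $T_f$, multiplied by the factor $1-O(h^3)\le1$ that rounds its trace down to an integer $N_\sigma$. The sector of $\cH_N$ with these particle numbers is $\bigotimes_\sigma\bigwedge^{N_\sigma}L^2(\T)$. We take for $\op^\init$ the product of the states associated with the $\gamma_\sigma$. Up to the factors $1-O(h^3)$, we have $\av\varrho=g_\hbar*\rho_f$, and $\tilde f$ is the convolution of $f$ with a probability density of first moment $O(\sqrt\hbar)$. Moreover $\cK=O(\hbar)$.

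Since $K\ge-C/L$, we can apply~\eqref{eq:lieb} with $w=K+C/L$ within each species. Different species are independent. Using~\eqref{eq:moll}, we get
\[
\cW\le\tfrac12\|\nabla K*(\av\varrho-\rho_f)\|^2+Ch^3\lesssim\sqrt\hbar ,
\]
while $\cW\ge-C\hbar^{1/4}$ by~\eqref{eq:Wr}.

For the mollifier $J_\delta$, we have $J_\delta F(z)=h^3\dG(A)$ with $0\le A\lesssim\delta^{-6}$. By~\eqref{eq:lieb}, the variance of this operator is at most $Ch^3\delta^{-6}J_\delta\tilde f(z)$. Hence
\[
D\lesssim\delta+\|J_\delta(\tilde f-f)\|+\|J_\delta(F-\tilde f)\Psi\|\lesssim\delta+\frac{\sqrt\hbar}\delta+h^{3/2}\delta^{-3}.
\]
The choice $\delta=\hbar^{1/4}$ proves (i).

(ii) For any state, let
\[
\cG=\fint\Big(\frac{|\xi|^2}2+\Phi\Big)(\tilde f-f)\dd z=\fint\Big|\frac{|\xi|^2}2+\Phi\Big|\,|\tilde f-f|\dd z .
\]
The two expressions agree because $0\le\tilde f\le1$. By~\eqref{eq:husimi}, $\cG=\cK+\fint(\av\varrho-\rho_f)\Phi+O(\sqrt\hbar)$. Since $U=\Phi-V_f$, it follows that
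\[
\frac{h^3}{L^3}\Big\langle H+\sum_iU(x_i)\Big\rangle=c_f+\cG+\cW+O(\sqrt\hbar),
\]
where $c_f$ does not depend on the state. The state constructed in (i) has $\cG+\cW\lesssim\sqrt\hbar$, so the same bound holds for any ground state. Since $\cT\lesssim1+\cG$, \eqref{eq:Wr} then gives $\cG+|\cW|\lesssim\hbar^{1/4}$.

For $\lambda\le1$ and each $x$, the set of $\xi$ such that $||\xi|^2/2+\Phi(x)|\le\lambda$ has measure $O(\lambda)$. Therefore
\[
\fint|\tilde f-f|\lesssim\lambda+\cG/\lambda\lesssim\hbar^{1/8}\qquad\text{for }\lambda=\hbar^{1/8}.
\]
As $F^2=F$ and $f^2=f$, we have $D^2\le\|(F-f)\Psi\|^2=\fint|\tilde f-f|$. Finally, $\cK=\cG-\fint\Phi(\tilde f-f)+O(\hbar)=O(\hbar^{1/8})$. Thus $\cD(0)\lesssim\hbar^{1/16}$. The last assertion follows from Theorem~\ref{thm:main}, applied to the global periodic solution with initial datum $f^\init$.
\end{proof}

\end{document}
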